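# Parameter estimation for the chaotic logistic map: rates between $n^{-1}$ and $n^{-2}$ via smoothing and matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study estimation of the parameter of the logistic map from one chaotic orbit observed with Gaussian noise of fixed variance. The best rate proved so far is $n^{-1/2}$, while computations going back to 1995 suggest that $n^{-2}$ may be possible. For almost every topologically mixing parameter, we prove that $n^{-2}$ is the optimal rate, up to a factor $n^{o(1)}$, as long as the noise level is below a positive threshold. At every noise level our estimator converges faster than $n^{-1}$. We also prove that $n^{-2}$ is unattainable under strong noise, and that the optimal exponent tends to one as the noise level grows. The estimator matches kernel statistics concentrated near the critical orbit and never fits a long trajectory.

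## 1. Brief introduction

Consider the model
$$
x_{t+1}=f_a(x_t)=ax_t(1-x_t),\qquad Y_t=x_t+\sigma\varepsilon_t,\qquad t=0,\dots,n-1. \tag{1.1}
$$
Only the $Y_t$ are observed. The $\varepsilon_t$ are independent standard normal variables, $\sigma>0$ is fixed and known, and $x_0$ is uniform on $[0,1]$ and independent of the noise. The moment estimator
$$
\tilde a_n=\sum_{t<n-1}Y_{t+1}\Big/\sum_{t<n-1}(Y_t-Y_t^2+\sigma^2) \tag{1.2}
$$
of $a$ is $\sqrt n$-consistent. We ask how much better one can do when $f_a$ is chaotic.

Our main result is that for almost every topologically mixing parameter $a$ there are $\sigma_0,\sigma_1\in(0,\infty)$ such that the rate $n^{-\beta_-+o(1)}$ is attained, and no exponent larger than $\beta_+$ is possible, where
$$
\beta_-=\frac{2}{2-\min\{1,(\sigma_0/\sigma)^4\}},\qquad
\beta_+=\frac{2}{2-\min\{1,(\sigma_1/\sigma)^2\}}. \tag{1.3}
$$
The optimal exponent is thus equal to 2 for $\sigma\le\sigma_0$, exceeds 1 for every $\sigma$, and tends to 1 as $\sigma\to\infty$.

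## 2. Introduction

Model (1.1) is the standard test case for inference on deterministic chaos, see [4, 15, 18]. The survey [13] identifies deterministic dynamics with observational noise as the setting with the least developed statistical theory. The basic difficulty is that an orbit depends with exponential sensitivity on $(a,x_0)$, so that criteria based on fitting the whole trajectory are extremely irregular. For many chaotic systems the states cannot even be recovered consistently under Gaussian noise, and Lalley and Nobel [10] asked whether estimation remains possible in that case.

The available theorems mostly concern consistency and identification. Maximum likelihood is consistent for classes of uniformly hyperbolic systems [12]. Least squares is consistent for families of zero entropy, including the subcritical logistic family, but can fail when the entropy is positive [14]. Identification of dynamic models by random features is studied in [20]. For the chaotic logistic map, Pisarenko and Sornette [18] single out the method of moments as the one method with a theoretical guarantee.

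Numerical evidence points to much faster rates. Hung [9] observed that most of the information on $a$ sits in rare stretches of data that follow a passage near the turning point. He proved an asymmetry of shadowing in parameter space, and reported errors proportional to $n^{-2}$ for an algorithm built on these observations. Horbelt and Timmer [8] also found scaling laws better than $n^{-1/2}$. To our knowledge, neither a rate faster than $n^{-1/2}$ nor a lower bound for arbitrary estimators has been proved for chaotic orbits in model (1.1).

Our matching step is in the spirit of the smooth and match principle of Gugushvili and Klaassen [7]. For ordinary differential equations, they avoid solving the system by inserting a kernel smoother into an averaged matching criterion. The smoother alone is inaccurate, but the averaging restores the parametric rate. We too replace trajectory fitting by the matching of averaged kernel statistics. Our kernel is generated by the dynamics, and it can be evaluated without bias from noisy observations.

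The gain over $\sqrt n$ comes from the location of the kernel. The invariant density has inverse square root spikes along the orbit of the turning point, see [19, 21]. Moving $a$ by $\delta$ displaces a mass of order $\sqrt\delta$ in these spikes. This mechanism underlies the $1/2$-Hölder dependence of the invariant measure on the parameter, established in [2]. A displacement of mass $\sqrt\delta$ is visible in a time average once $\delta\gg n^{-1}$. If the relevant passages can also be recognised through the noise, it is visible once $\delta\gg n^{-2}$.

Section 3 defines the estimator and states the results, and Section 4 discusses their scope. The proofs are in Section 5. They rest on five lemmas, which are proved in the Appendix.

## 3. Results

Write $f=f_a$, $c=1/2$ and
$$
c_j=f^j(c),\qquad \Delta_j=(f^{j-1})'(c_1),\qquad D_j=|\Delta_j|,\qquad D_0=1,\qquad \lambda(a)=\liminf_j j^{-1}\log D_j .
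$$
For $a\in(3.5,4)$ the *core* $\mathcal C=[c_2,c_1]$ is mapped onto itself. Let $\mathcal A$ be the set of such $a$ for which $f$ is topologically mixing on $\mathcal C$. This set has positive Lebesgue measure [3, 21].

An *$m$-cylinder* is a maximal open subinterval of $[0,1]$ on which $f^m$ is monotone. We write $U\preceq V$ if $U\le \exp\{C(\log n)^{14/15}\}V$ for large $n$. Constants may depend on $\sigma$ and on the integer $K$ in the following condition.

**Condition 3.1.** The parameter $a\in(3.5,4)$ has these properties.

(i) $c_2\ge1/K$, and $|c_i-c_j|\ge (j+1)^{-K}$ for $0\le i<j$.

(ii) Every $m$-cylinder has length at most $Ke^{-m/K}$.

(iii) $f^k(J)\supset\mathcal C$ for every interval $J\subset[0,1]$ and every $k\ge K\log(2/|J|)$.

(iv) If $L\ge K$ and $\delta=|a'-a|\le L^{-K}/D_L$, then for $1\le j\le L$
$$
\tfrac12\le\frac{\Delta_j(a')}{\Delta_j(a)}\le2,\qquad |c_j(a')-c_j(a)|\le KD_j\delta,\qquad |c_L(a')-c_L(a)|\ge D_L\delta/K .
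$$

(v) If $L\ge K$, $\ell=\lfloor\sqrt L\rfloor$, $j\le L$ and $1\le i\le j-L^{2/3}$, then
$$
\int_{\mathcal H_j}|z-c_i|^{-1/2}dz\le\Big(\frac{D_j}{D_{j+\ell}}\Big)^{1/2},\qquad 
\mathcal H_j=\Big\{z\in[0,1]:\sum_{t<\ell}(f^t(z)-c_{j+t})^2\le \frac\ell K\Big\}.
$$

Part (v) says that other orbits rarely imitate a stretch of the critical orbit. Let $\mathcal G_K$ be the set of parameters satisfying the condition.

**Proposition 3.1.** *Almost every $a\in\mathcal A$ has $\lambda(a)>0$ and belongs to $\mathcal G_K$ for some $K$.*

We now describe the smoothing step for a fixed $K$. Put
$$
\eta=\frac1{2K},\qquad \sigma_0^2=\frac{\eta}{50},\qquad \kappa=\tfrac12\min\{1,(\sigma_0/\sigma)^4\},
$$
$$
b=\lceil\log^2n\rceil,\qquad T=b^{C_1},\qquad \rho=T^{-C_2}.
$$
The integer $C_1$ is chosen in Lemma A.3, and $C_2$ is then taken large enough.

Consider two parameters in $\mathcal G_K$ at distance $\delta\in[n^{-2},n^{-1/3}]$. Let $L$ be the first index at which $D_L\delta\ge\rho$ for the smaller of them. By (iv), $D_L\asymp\rho/\delta$ for both, and $\Delta_L$ has the same sign for both. Label them $a,a'$ so that $c_L(a)-c_L(a')$ has this sign. Quantities without an argument refer to $a$.

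Let $k$ be the first index for which the *bandwidth* $h=D_L/D_{L+k}$ is at most $\rho^{3/2}$. Our kernel is
$$
\mathcal K(z)=\frac{f^k(z)-c_{L+k}}{(z-c_L)(f^k)'(c_L)}=\prod_{j<k}\frac{1-f^j(z)-c_{L+j}}{1-2c_{L+j}} . \tag{3.1}
$$
The two expressions agree because $f(z)-f(\zeta)=a(z-\zeta)(1-z-\zeta)$. The first shows that $\mathcal K$ is concentrated within about $h$ of $c_L$. The second is linear in each successive state, so that $\mathcal K^2$ has a simple unbiased estimator.

With $\ell=\lfloor\sqrt L\rfloor$, let $A$ be the event that
$$
\sum_{t=j}^{j+\ell-1}(Y_{T+t}-c_t)^2\le\ell(\sigma^2+\eta/4)\quad\text{for all multiples $j$ of $\ell$ in }[0,L-\ell]. \tag{3.2}
$$
On this event the data resemble the critical orbit. With $\tau=T+L$, set
$$
S=S_{a,a'}=S_{a',a}=1_A\prod_{j<k}\frac{(1-Y_{\tau+j}-c_{L+j})^2-\sigma^2}{(1-2c_{L+j})^2}.
$$
For large $n$ this is a function of $Y_T,\dots,Y_{2T-1}$. The next two propositions control its variance and its mean.

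**Proposition 3.2.** *Uniformly over such pairs, $P_a(A)+P_{a'}(A)\preceq\delta^\kappa$.*

**Proposition 3.3.** *If $C_2$ is large enough, then $E_aS-E_{a'}S\ge\sqrt{\delta\rho}$ for all large $n$ and all such pairs.*

For the matching step, let $\bar S$ be the average of the shifts of $S$ by $2jT$, $0\le j<\lfloor n/2T\rfloor$. Let $\mathcal N$ be a maximal $5^{-2T}$-separated subset of $\mathcal G_K$, and put $\delta_n=n^{-1/(1-\kappa)}\exp\{(\log n)^{19/20}\}$. Define $\hat a_{n,K}$ as a minimiser of
$$
M_n(\theta)=\max_{\theta'\in\mathcal N:\ \delta_n\le|\theta-\theta'|\le n^{-1/3}}\frac{|\bar S_{\theta,\theta'}-E_\theta S_{\theta,\theta'}|}{\sqrt{\rho|\theta-\theta'|}}
$$
over those $\theta\in\mathcal N$ with $|\theta-\tilde a_n|\le2n^{-2/5}$. An empty maximum is zero.

Finally, let $\hat a_n=\hat a_{n,\hat K}$, where $\hat K$ is the least $K$ with $\operatorname{dist}(\tilde a_n,\mathcal G_K)\le n^{-2/5}$. If any step is undefined, use $\tilde a_n$ instead.

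**Theorem 3.1.** *For almost every $a\in\mathcal A$ there is $\sigma_0=\sigma_0(a)>0$ such that for every $\sigma>0$, with $\beta_-$ as in (1.3),*
$$
\limsup_{n\to\infty}\frac{\log|\hat a_n-a|}{\log n}\le-\beta_-\qquad P_a\text{-almost surely}.
$$

By Fubini's theorem the same holds for Lebesgue almost every fixed $x_0$.

We turn to lower bounds. Let $P_a^n$ denote the law of $(Y_0,\dots,Y_{n-1})$.

**Proposition 3.4.** *Fix $\lambda>0$ and put $\kappa_1=\min\{1/2,1/(\lambda\sigma^2)\}$. Suppose that $a,a'\in\mathcal G_K$ both satisfy $D_j\ge e^{\lambda j}/K$ for all $j$, and that $|a-a'|\le\delta$ with $\delta\in[n^{-3},n^{-1}]$. Then*
$$
\|P_a^n-P_{a'}^n\|_{TV}^2\preceq n\delta^{1-\kappa_1}+n^{-2}.
$$

**Theorem 3.2.** *Define $\beta_+(a)$ by (1.3) with $\sigma_1^2=2/\lambda(a)$. For every $\sigma>0$, every $\gamma>0$ and every sequence of estimators $\theta_n$,*
$$
\int_{\mathcal A}P_a\big(|\theta_n-a|\le n^{-\beta_+(a)-\gamma}\big)\,da\to0 .
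$$

In particular, no estimator has an exponent larger than $\beta_+(a)$ on a set of parameters of positive measure.

## 4. Discussion

The theorems confirm the rate $n^{-2}$ for $\sigma\le\sigma_0(a)$ and refute it for $\sigma^2>2/\lambda(a)$. They also show that 1 is the largest exponent available at all noise levels. There is no conflict with the usual parametric lower bound, since by Proposition 3.3 expectations move like $\sqrt\delta$ and the model is not regular.

Some initial values have to be excluded. For instance, if the orbit starts at the fixed point $1-1/a$, then (1.1) is a Gaussian location model.

Several questions remain open. For $\sigma>\sigma_0$ the exponents in (1.3) differ, so we have not located the transition or found the exact exponent beyond it. We have not removed the factors $n^{o(1)}$, and we do not treat chaotic parameters whose attractor is a cycle of several intervals. The estimator uses only orbits of polylogarithmic length, but we make no claim about its computational cost.

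## 5. Proofs

The symbol $\lesssim$ hides a constant factor, and $m^C$ stands for $(m+2)^C$. A quantity is *negligible* if it is $O(n^{-r})$ for every $r$, uniformly over $\mathcal G_K$. We write $H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$.

Put $R=(\log n)^{3/5}$ and $m_n=\lfloor\exp\{(\log n)^{2/3}\}\rfloor$. Let $\mathcal Y$ be the set of vectors $y$ such that $\sum y_t^2\le R^2$ over every stretch of at most $\log n$ consecutive indices. The observations lie outside $\mathcal Y$ with negligible probability.

**Proof of Proposition 3.1.** Maps with $a\in\mathcal A$ have no attracting cycle. By Theorems A and B of [1], almost all of them satisfy $\lambda(a)>0$ and $|c_j-c|\gtrsim j^{-2}$ for $j\ge1$. When $\lambda(a)>0$, the following facts are known.

- The maximal length of an $m$-cylinder decays exponentially [16], which is (ii).
- $|f^{-m}(E)|\lesssim|E|^{1/2}$ for all measurable $E$, uniformly in $m$ [17].
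- The ratio $\partial_ac_j/\Delta_j=\sum_{i=1}^j c_i/(a\Delta_i)$ has a nonzero limit [11].

Split these parameters into countably many sets on each of which all the constants are uniform, and fix one such set $\mathcal E$. The passage from phase space to parameter space below follows the pattern of [3].

*Part (iv).* Pull back the interval of radius $L^{-5}$ about $c_L$ along the critical orbit. All the pullbacks have length $O(L^{-5/2})$, so for large $L$ they avoid $c$. The pullback at $c_j$ therefore lies in an $(L-j)$-cylinder. Koebe's distortion theorem and (ii) give
$$
D_L/D_j\ge L^{-C}e^{(L-j)/C_*},\qquad1\le j\le L . \tag{5.1}
$$

Let $\omega_L$ be the interval of radius $L^{-K_0}/D_L$ about $a$, and move $a'$ away from $a$ within it. As long as the ratios $\Delta_j(a')/\Delta_j(a)$, $j\le L$, stay in $[1/2,2]$, we have $|\partial_ac_j|\lesssim D_j$. By (5.1) this gives $|c_j(a')-c_j(a)|\le L^{C-K_0}$. Since $|c_j-c|\gtrsim j^{-2}$, for large $K_0$ the ratios are then $1+o(1)$ as $L\to\infty$. By continuity this holds on all of $\omega_L$, and hence $|\partial_ac_L|\asymp D_L$ there.

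This proves (iv). It also shows that $c_L$ maps $\omega_L$, with bounded distortion, onto an interval of length $\asymp L^{-K_0}$.

We shall use the following consequence of the Besicovitch covering theorem. If each point of a set of parameters is the centre of an interval in which the set has relative outer measure at most $p$, then the set has outer measure $O(p)$.

*Part (i).* Let $j-i\ge C'\log j$ with $C'$ large. By (5.1), $c_i$ varies by at most $j^{-K_0-3}$ on $\omega_j$. So $|c_i-c_j|\le j^{-K_0-3}$ holds on a fraction $O(j^{-3})$ of $\omega_j$. By the Borel–Cantelli lemma, for almost every $a\in\mathcal E$ it holds for only finitely many such pairs.

If $p=j-i<C'\log j$, choose a multiple $qp$ between $2C'\log j$ and $3C'\log j$. The inequality $|c_{i+qp}-c_i|\le q4^{qp}|c_j-c_i|$ reduces this case to the previous one. In particular the critical orbit is infinite, and (i) follows.

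*Part (iii).* By (ii), an interval of length $r$ contains a cylinder of order $O(\log(2/r))$. The image of this cylinder has its endpoints in $\{0,c_1,c_2,\dots\}$, so by (i) its length is at least $(\log(2/r))^{-C}$. Repeating the argument, we reach a fixed length in a total of $O(\log(2/r))$ steps.

A mixing piecewise monotone interval map sends every interval onto the whole interval after finitely many steps, and every point of $(0,1)$ eventually enters $\mathcal C$. By compactness, boundedly many further steps therefore cover $\mathcal C$.

*Part (v).* Fix $L,i,j$ and $a\in\mathcal E$, and let $\nu(dz)=|z-c_i|^{-1/2}dz$ on $[0,1]$. Put
$$
\mathcal H(\zeta)=\Big\{z:\sum_{t<\ell}(f^t(z)-f^t(\zeta))^2\le2\ell/K\Big\}.
$$
Let $z\in\mathcal H(\zeta)$ and $r>0$. The two orbits can lie on different sides of $c$ only when $|f^t(\zeta)-c|\le r$, or at one of at most $2\ell/(Kr^2)$ other times. Visits of the first kind have a frequency that tends to zero with $r$, because $c$ is not periodic. Fix $\vartheta=1/(5C_*)$. For large $K$ and $L$ it follows that each $\mathcal H(\zeta)$ meets at most $e^{\vartheta\ell}$ cylinders of order $\ell$.

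The integral of $|(f^\ell)'|$ over a cylinder is at most 1. Hence, by symmetry,
$$
\int\nu(\mathcal H(\zeta))\,|(f^\ell)'(\zeta)|\,d\zeta=\int\nu(dz)\int_{\mathcal H(z)}|(f^\ell)'(\zeta)|\,d\zeta\lesssim e^{\vartheta\ell}.
$$
So $\nu(\mathcal H(\zeta))\le e^{2\vartheta\ell}/|(f^\ell)'(\zeta)|$ outside a set of $\zeta$ of measure $O(e^{-\vartheta\ell})$. The point $\zeta=c_j(a')$ is exceptional for a fraction at most $L^Ce^{-\vartheta\ell}$ of the $a'\in\omega_j$.

On $\omega_j$ both the parameter and $c_i$ vary by at most $\exp(-L^{2/3}/C)$, which is smaller than every fixed power of $4^{-\ell}$. For nonexceptional $a'\in\omega_j\cap\mathcal E$, the integral in (v) at $a'$ is therefore at most
$$
2e^{2\vartheta\ell}D_j(a')/D_{j+\ell}(a')+o(4^{-\ell}).
$$
By (5.1) and the choice of $\vartheta$, this is at most $(D_j(a')/D_{j+\ell}(a'))^{1/2}$ for large $L$. The exceptional fractions are summable over $L,i,j$, so the Borel–Cantelli lemma gives (v). Each part of the condition becomes weaker as $K$ grows, so one $K$ serves for all. ∎

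**Proof of Proposition 3.2.** By (iv) the two critical orbits differ by $O(\rho)$ up to time $L$. It is therefore enough to treat each parameter with its own critical orbit, and with $\eta/2$ in place of $\eta/4$ in (3.2). Note that $L\asymp\log n$ by Lemma A.1(d).

Put $\alpha=\eta/\sigma^2$ and $s=\min\{\alpha/8,1/6\}$. If $d\in\mathbb R^\ell$ satisfies $\|d\|^2\ge\eta\ell$, then Chernoff's bound gives
$$
P\big(\|d+\sigma\varepsilon\|^2\le\ell(\sigma^2+\eta/2)\big)
\le\Big(\frac{e^{s(1+\alpha/2)-s\alpha/(1+2s)}}{\sqrt{1+2s}}\Big)^{\ell}\le e^{-s\alpha\ell/8}\le4^{-\kappa\ell}.
$$

Let $\mathcal H_j'$ be the union of the $\ell$-cylinders contained in $\mathcal H_j$. By (ii), orbit segments starting in the same $\ell$-cylinder are at bounded Euclidean distance. So, given the orbit, block $j$ satisfies its inequality with probability at most
$$
\psi_j=1\{x_{T+j}\in\mathcal H'_j\}+4^{-\kappa\ell}.
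$$
Let $\mathcal F_j$ be generated by the $(T+j)$-cylinder of $x_0$. Then $\psi_j$ is $\mathcal F_{j+\ell}$-measurable.

Call $j$ *old* if the image of this cylinder under $f^{T+j}$ has an endpoint $c_i$ with $i>j-L^{2/3}$. This event is in $\mathcal F_j$, and $j=0$ is always old. If $j$ is old, then $x_{T+j-i}$ lies in an $i$-cylinder adjacent to $c$. Lemma A.1(a),(b) and $|f'|\le4$ give
$$
P(j\text{ is old})\preceq D_j^{-1/2}\lesssim D_j^{-\kappa}.
$$
If $j$ is not old, then Lemma A.1(a),(d) and (v) give
$$
E[\psi_j\mid\mathcal F_j]\le T^C(D_j/D_{j+\ell})^{\kappa}.
$$

Split according to the last old block $j$, and condition successively on the later blocks, starting from the final one. The product telescopes, so that
$$
P(A)\le\sum_jP(j\text{ is old})\,T^{CL/\ell}\,4^{2\ell}(D_j/D_L)^\kappa\preceq D_L^{-\kappa}\preceq\delta^\kappa .\qquad∎
$$

**Proof of Proposition 3.3.** In this proof $B$ denotes a power of $T$. Its exponent may change from line to line, but does not depend on $C_2$. By Lemma A.1(d), $k=O(\log\log n)$, so $m=\tau+k\le2T$. Also $h\asymp\rho^{3/2}$.

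Given the orbit, $S$ has mean $\Phi=\psi W^2$. Here $\psi$ is the conditional probability of $A$, and $W$ is the product in (3.1) with $x_{\tau+j}$ in place of $f^j(z)$. The denominators in that product multiply to at least $4^{-k}$ in absolute value. Hence $\Phi$, as a function on $[0,1]^m$, has a Lipschitz constant bounded by a power of $\log n$.

Along orbits of $f_a$ we have $W=\mathcal K(x_\tau)$, and along orbits of $f_{a'}$ we have $W=\mathcal K(x_\tau)+O(C^k\delta)$. By (i), the disc of radius $1/B$ about $c_{L+k}$ contains no critical value of $f^k$. Koebe's theorem and (3.1) give
$$
\tfrac12\le\mathcal K(z)\le2\ \text{ for }|z-c_L|\le h/B,\qquad|\mathcal K(z)|\le B\min\{1,h/|z-c_L|\}. \tag{5.2}
$$

Let $u=\min_{t<m}|x_t-c|$ and $v=\sqrt{\delta/\rho}$. By Lemma A.4,
$$
E_aS-E_{a'}S\ge Q_1-Q_2-Q_3,
$$
where
$$
Q_1=E_a[\Phi;u<v],\qquad Q_2=E_a\big[|\Phi(x)-J\Phi(x')|;u\ge v\big],\qquad Q_3=E_{a'}[\Phi;u<2v].
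$$

*The term $Q_1$.* By Lemma A.1(b), the $L$-cylinders adjacent to $c$ have length $v$ up to a factor $B$. Suppose that $|x_T-c|\le v\sqrt h/B$. Then $\psi\ge1/2$, by (ii) and the chi-square tail bound. Moreover $W\ge1/2$, by (A.1) and (5.2). The density of $x_T$ is at least $1/B$ on $\mathcal C$ by Lemma A.2. Thus
$$
Q_1\ge\sqrt\delta\,\rho^{1/4}/B .
$$

*The term $Q_2$.* Lemma A.1(a) gives $P(u\le s)\le Bs$, and $\Phi\le B$ along orbits by (5.2). Therefore
$$
Q_2\le\delta(\log n)^{O(1)}E[u^{-1};u\ge v]+B\delta E[u^{-2};u\ge v]\le B\delta/v=B\sqrt{\delta\rho}.
$$

*The term $Q_3$.* Here cylinders and iterates refer to $f_{a'}$. Let $I$ be the interval centred at $c_L(a)$ with radius $|c_L(a)-c_L(a')|/2\asymp\rho$. If $x_\tau\notin I$, then $\Phi\le B\rho$ by (5.2), and this part contributes at most $Bv\rho$. For the remaining part we show that
$$
P_{a'}(|x_s-c|<2v,\ x_\tau\in I)\le Bv\rho,\qquad s<m. \tag{5.3}
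$$

By our labelling, a cylinder image with endpoint $c_L(a')$ lies on the side of this point that faces away from $I$. All other possible endpoints are at distance at least $1/B$ from $I$. Consequently, given any cylinder of order $j\le m$, the density of $x_j$ is at most $B$ on $I$.

Also $|(f^j)'|\le B/|Z|$ on a $j$-cylinder $Z$, by (A.1). So a point of $Z$ that $f^j$ sends into $I$, or to within $2v$ of $c$, is at distance at least $|Z|/B$ from $\partial Z$.

Suppose $s<\tau$, and put $j=\tau-s$. Consider the $j$-cylinders containing a point within $2v$ of $c$ that $f^j$ sends into $I$. They do not contain $c$, so each has length at most $Bv$, and so does their union. Within each, a fraction at most $B\rho$ is sent into $I$. The density of $x_s$ near $c$ is at most $B$, and (5.3) follows.

Suppose $s\ge\tau$, and put $j=s-\tau$. The event is empty if $j=0$. Otherwise consider the $j$-cylinders $Z$ containing a point of $I$ that $f^j$ sends to within $2v$ of $c$. If $c_L(a')\notin Z$, then $|Z|\le B\rho$. If $c_L(a')\in Z$, then $|c_{L+j}(a')-c|\le2v+B\rho/|Z|$, and (i) again gives $|Z|\le B\rho$. These cylinders thus have total length at most $B\rho$. Within each, a fraction at most $Bv$ is sent to within $2v$ of $c$. The density of $x_\tau$ on $I$ is at most $B$, and (5.3) follows.

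Hence $Q_3\le Bv\rho=B\sqrt{\delta\rho}$. Altogether,
$$
E_aS-E_{a'}S\ge\sqrt\delta\,\big(\rho^{1/4}/B-B\rho^{1/2}\big),
$$
which is at least $\sqrt{\delta\rho}$ when $C_2$ is large. ∎

**Proof of Theorem 3.1.** Let $a\in\mathcal G_K$. The orbit enters $\mathcal C$ within $\log^2n$ steps, except with negligible probability. The denominator in (1.2) is then of order $n$. The numerator minus $a$ times the denominator is a centred sum of linear and quadratic Gaussian terms. So $|\tilde a_n-a|\le n^{-2/5}$, except with negligible probability.

Choose $a_*\in\mathcal N$ within $5^{-2T}$ of $a$. The laws $P_a^{2T}$ and $P_{a_*}^{2T}$ differ by $O(T(4/5)^{2T})$ in total variation. By Lemma A.3(a), we may therefore treat the windows used in $\bar S$ as independent, each with its law under $a_*$.

Take $\theta'\in\mathcal N$ with $\delta=|\theta'-a_*|\in[\delta_n,n^{-1/3}]$, and let $S=S_{a_*,\theta'}$. On $\mathcal Y$ we have $|S|\le(CR^2)^k\preceq1$, and restricting to $\mathcal Y$ changes the mean negligibly. By Proposition 3.2, $ES^2\le C^kP(A)\preceq\delta^\kappa$. Bernstein's inequality bounds the probability that the restricted average deviates from its mean by $\sqrt{\delta\rho}/3$ by
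$$
2\exp\big\{-n\delta^{1-\kappa}e^{-C(\log n)^{14/15}}\big\}.
$$
By the choice of $\delta_n$, this stays negligible after summing over the $O(5^{2T})$ values of $\theta'$. Thus $M_n(a_*)<1/2$, except with negligible probability.

On that event, Proposition 3.3 gives $M_n(\theta)>1/2$ for every admissible $\theta$ with $|\theta-a_*|\ge\delta_n$. Hence
$$
\sup_{a\in\mathcal G_K}P_a(|\hat a_{n,K}-a|>2\delta_n)\ \text{ is negligible}.
$$
For fixed $n$ the law $P_a^n$ is continuous in $a$ in total variation. The bound therefore extends to the closure of $\mathcal G_K$, with $3\delta_n$ in place of $2\delta_n$.

By Proposition 3.1, for almost every $a\in\mathcal A$ there is a least $K(a)$ such that $a$ lies in the closure of $\mathcal G_{K(a)}$. Almost surely $\hat K=K(a)$ for all large $n$. The Borel–Cantelli lemma gives the theorem with $\sigma_0(a)^2=1/(100K(a))$. ∎

**Proof of Proposition 3.4.** Take $m=m_n$, and let $E_t(u)=\{|x_t-c|\le u\}$. Write $g(y\mid x)$ for the density of $m$ observations given the orbit, $p_a$ for their marginal density, and $p_a(y;E)=E_a[g(y\mid x);E]$.

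Apply Lemma A.4 with $v=B_0\sqrt\delta$. For $y\in\mathcal Y$ and a matched pair of orbits $x,x'$,
$$
|Jg(y\mid x')-g(y\mid x)|\preceq\delta\,u(x)^{-2}g(y\mid x).
$$
Unmatched orbits pass within $2v$ of $c$, and $B_0\preceq1$. Summing over dyadic $u\in[\sqrt\delta,1]$, we obtain
$$
|p_a(y)-p_{a'}(y)|\preceq\sum_{t<m}\sum_u\frac\delta{u^2}\big\{p_a(y;E_t(u))+p_{a'}(y;E_t(u))\big\},\qquad y\in\mathcal Y .
$$

Now use $H^2\le\int(p_a-p_{a'})^2/(p_a+p_{a'})$, the triangle inequality and Lemma A.5. They give
$$
H(P_a^m,P_{a'}^m)\preceq\sum_u\delta u^{-1-\kappa_1}\lesssim\delta^{(1-\kappa_1)/2}.
$$
Lemma A.3(b) completes the proof. ∎

**Proof of Theorem 3.2.** We may assume $\gamma<1$. Fix $K$ and a rational $\lambda>0$. Let $F$ be the closure of the set of parameters allowed in Proposition 3.4, and put $\beta=1/(1-\kappa_1)$ and $\delta=n^{-\beta-\gamma/4}$. By that proposition and continuity, $\|P_a^n-P_{a'}^n\|_{TV}\to0$ uniformly over $a,a'\in F$ with $|a-a'|\le\delta/2$.

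Partition $[3.5,4]$ into $O(1/\delta)$ intervals of length at most $\delta/2$. In each interval that meets $F$, replace $P_a$ by the law at one of its points in $F$. Fubini's theorem gives
$$
\int_FP_a\big(|\theta_n-a|\le n^{-\beta-\gamma/2}\big)\,da\le o(1)+O(n^{-\beta-\gamma/2}/\delta)\to0 .
$$
By Proposition 3.1, almost every $a\in\mathcal A$ lies in one of these countably many sets $F$ with $\beta<\beta_+(a)+\gamma/2$. Since the integrand is bounded, the theorem follows. ∎

## Appendix: Auxiliary results

All parameters in this appendix belong to $\mathcal G_K$.

### A.1. Cylinders and loss of memory

Let $Z$ be an $m$-cylinder. The endpoints of $f^m(Z)$ lie in $\{0,c_1,\dots,c_m\}$, so $|f^m(Z)|\ge m^{-C}$. An endpoint $c_i$ comes from an endpoint $x^*$ of $Z$ with $f^{m-i}(x^*)=c$, and we call such an endpoint *critical*. For $x\in Z$, let $d(x)$ be the distance from $f^m(x)$ to the nearest critical endpoint. Let $u_m$ be the common length of the two $m$-cylinders adjacent to $c$.

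**Lemma A.1.** *With $\approx$ denoting equality up to a factor $m^C$,*
$$
|(f^m)'(x)|\approx d(x)^{1/2}/|Z|,\qquad|x-x^*|\approx|Z|\,|f^m(x)-c_i|^{1/2}. \tag{A.1}
$$
*Consequently:*

*(a) Given $x_0\in Z$, the density of $x_m$ on $f^m(Z)$ lies between $m^{-C}$ and $m^C\sum|z-c_i|^{-1/2}$, where the sum is over the critical endpoints. It is at most $m^C$ within $m^{-C}$ of $c$, and $P(|x_m-c|\le u)\le m^Cu$.*

*(b) $u_m\approx D_m^{-1/2}$.*

*(c) $|(f^m)'(x)|\ge m^{-C}\min_{t<m}|f^t(x)-c|$.*

*(d) $D_{j+m}/D_j\ge(j+m)^{-C}e^{m/K}$ for $j\ge1$.*

*Proof.* Choose $r=m^{-C}$ so that $0,c_1,\dots,c_m$ are more than $4r$ apart. The critical values of the complex polynomial $f^m$ are $c_1,\dots,c_m$. The inverse branch $\varphi:f^m(Z)\to Z$ therefore extends univalently to the plane slit along $\mathbb R\setminus f^m(Z)$. By Koebe's theorem, $|\varphi'|$ varies by at most a factor $m^C$ among points at distance at least $r$ from the endpoints. Near an endpoint 0, $\varphi$ is univalent on a disc of radius $4r$.

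Near a critical endpoint $c_i$, pull back the disc of radius $4r$. The first $i-1$ steps are univalent, and the next is a square root. The remaining steps are univalent, since otherwise the disc would contain some $c_{i+j}$ with $1\le j\le m-i$. Thus $\varphi(z)=\Psi(|z-c_i|^{1/2})$, with $\Psi$ univalent on the disc of radius $2\sqrt r$.

Koebe's theorem applied to $\Psi$ now shows that $|\varphi'|d^{1/2}$ is constant on all of $f^m(Z)$ up to a factor $m^C$. Integration identifies the constant as $|Z|$, and gives (A.1) and (a).

For (b), let $x\to c$ in the second relation of (A.1), using $|f^m(x)-c_m|\sim aD_m(x-c)^2$. For (c), let $c_i$ be the nearest critical endpoint. The point $f^{m-i}(x)$ lies in an $i$-cylinder adjacent to $c$, so $|f^{m-i}(x)-c|\le m^Cd(x)^{1/2}$. For (d), apply (A.1) at $x=c_j$, and use (i) and (ii). ∎

For $y\in\mathbb R^m$ and an initial subdensity $\phi$, let $M_y\phi(z)$ be the joint subdensity of $(Y_0,\dots,Y_{m-1})$ and $x_m$ at $(y,z)$. Put
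$$
w_m(z)=1+\sum_{i=1}^m|z-c_i|^{-1/2},\qquad k_m=\lceil C_0\log(m+2)\rceil,
$$
with $C_0$ large. A cylinder of nonpositive order is understood to be $(0,1)$.

**Lemma A.2.** *Let $m\le2m_n$, $y\in\mathcal Y$, and let $Z$ be an $(m-k_m)$-cylinder. Then*
$$
\Lambda_m^{-1}1_{\mathcal C}\le\frac{M_y1_Z}{\int M_y1_Z}\le\Lambda_mw_m,\qquad\Lambda_m=m^Ce^{CR\sqrt{k_m}}\preceq1 .
$$
*The density of $x_m$ given only $x_0\in Z$ satisfies the same bounds with $m^C$ in place of $\Lambda_m$.*

*Proof.* Consider first the case without observations. The upper bound follows from Lemma A.1(a). By the same lemma, the density at time $m-k_m$ is at least $m^{-C}$ on an interval of length at least $m^{-C}$. By (iii) this interval covers $\mathcal C$ after $k_m$ steps, with derivative at most $4^{k_m}$. This gives the lower bound.

Next, two orbits starting in $Z$ are at distance at most $\min\{1,Ke^{-(m-k_m-t)/K}\}$ at time $t$. The logarithm of the Gaussian density has derivative at most $(|y_t|+1)/\sigma^2$ in its mean. Hence $\log g(y\mid\cdot)$ oscillates by at most $CR\sqrt{k_m}$ on $Z$. ∎

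**Lemma A.3.** *(a) If $C_1$ is large, then the windows $(Y_t:(2j+1)T\le t<(2j+2)T)$, $0\le j<\lfloor n/2T\rfloor$, are at negligible total variation distance from independent copies of the first window.*

*(b) For any two parameters,*
$$
\|P_a^n-P_{a'}^n\|_{TV}^2\lesssim n\log n\;H^2(P_a^{m_n},P_{a'}^{m_n})+n^{-2}.
$$

*Proof.* We first approximate the observations by a hidden Markov model.

*Step 1: resampling.* At each multiple of $b$, replace the state by a uniform point of its $(b-k_b)$-cylinder. We claim that this changes the law of the first $2n$ observations negligibly. Removing the replacements one at a time, starting with the earliest, it suffices to treat a single replacement in the original process, at a time $t\le2n$.

Put $r=\exp\{-(\log n)^{3/2}\}$. The cylinders in question have length at most $r^2$. Those within $r$ of $\{0,1,c_1,\dots,c_t\}$ contain $x_t$ with probability at most $n^C\sqrt r$, by Lemma A.1(a).

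On any other cylinder, the joint density of the past observations and $x_t$ is $\sum_\varphi g(y\mid\varphi(z))|\varphi'(z)|$, summed over the real inverse branches of $f^t$. Each branch is univalent on a disc of radius $r$. By Koebe's theorem, $\log|\varphi'|$ and all the earlier states vary by $O(r)$ on the cylinder. For $y\in\mathcal Y$ the density is thus constant there up to a factor $1+O(nRr)$. This proves the claim.

From now on we work with the resampled process. Its states $\xi_i$ just before the replacements form a Markov chain. By Lemma A.2 its transition density is at least $b^{-C}1_{\mathcal C}$. Doeblin's argument shows that after $b^{C_1-1}$ steps the chain has forgotten its start, up to a negligible error. This gives (a).

*Step 2: conditional forgetting.* We couple backward chains, a standard device for hidden Markov models, cf. [6].

Let $\Gamma=\{z\in\mathcal C:w_b(z)\le b^{C'}\}$. The set of points that are outside $\mathcal C$ after $k$ iterations has measure $O((2/3)^k)$, since $f(x)\ge3x/2$ on $[0,c_2]$. For large $C_0$ and $C'$, the density bounds above therefore give
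$$
P(\xi_{i+1}\notin\Gamma\mid\xi_i)\le1/10 . \tag{A.2}
$$

Group the observations into consecutive vectors $V_1,V_2,\dots$ of length $sb$, where $s=\lfloor m_n/(3b)\rfloor$. Fix $j$, and relabel the states bounding the blocks of $V_j$ as $\xi_0,\dots,\xi_s$. Given $V_j$, the reversed sequence is a Markov chain. Its transition density from $z$ to $v$ is proportional to
$$
\pi(v)\,M_y1_{Z(v)}(z)/|Z(v)| .
$$
Here $y$ is the intervening block of observations, $Z(v)$ is the cylinder of $v$, and $\pi$ is the density of $v$ given the earlier observations in $V_j$. For $V_j\in\mathcal Y$ and $z\in\Gamma$, Lemma A.2 shows that this transition law dominates $p=\Lambda_b^{-2}b^{-C'}$ times a probability law that does not depend on $z$.

Given $V_j$, start two copies of the reversed chain independently. Let them merge with probability $p$ whenever both are in $\Gamma$. Unconditionally, each copy has the law of the original chain. By (A.2), both are in $\Gamma$ for at least $s/3$ steps, except with probability $O(e^{-s/C})$. So they fail to merge with probability at most
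$$
(1-p)^{s/3}+O(e^{-s/C})+P(V_j\notin\mathcal Y).
$$
This is negligible, because $\log(1/p)\lesssim R\sqrt{\log\log n}=o(\log s)$.

Thus $\xi_0$ and $\xi_s$ are conditionally independent given $V_j$, up to a negligible expected error in total variation. The same then holds for $(V_1,\dots,V_{j-1})$ and $V_{j+1}$. Hence $(V_j)$ is negligibly close to the Markov chain with the same laws of consecutive pairs. By Step 1, each of these laws is negligibly close to a marginal of $P_a^{m_n}$, namely that of $(V_1,V_2)$ or of $(V_2,V_3)$.

*Step 3: comparing the chains.* Let $P$ and $Q$ be corresponding transition kernels of the Markov chains for $a$ and $a'$, the initial laws included. Replace each $Q$ by $(1-n^{-2})Q+n^{-2}P$. This changes the second chain by at most $1/n$ in total variation, and bounds the likelihood ratio of each step by $n^2$.

The Kullback–Leibler divergence of a step is then $O(\log n)H^2(P,Q)$, see Lemma 5 of [5]. By the triangle inequality, the expectation of $H^2(P,Q)$ under the first chain is at most four times the squared Hellinger distance between the pair laws. The chain rule and Pinsker's inequality give (b). ∎

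### A.2. Passages near the critical point

**Lemma A.4.** *Let $|a-a'|\le\delta$ and $u(x)=\min_{t<m}|x_t-c|$. There is $B_0=m^C$ such that, for $v\ge B_0\sqrt\delta$, the $f_a$-orbits with $u(x)\ge v$ can be mapped injectively to $f_{a'}$-orbits $x'$ in $[0,1]$ with*
$$
\max_{t\le m}|x_t'-x_t|\le B_0\delta/u(x),\qquad|J-1|\le B_0\delta/u(x)^2 .
$$
*Here $J$ is the Jacobian of $x_0\mapsto x_0'$. The image contains every $f_{a'}$-orbit with $u(x')\ge2v$.*

*Proof.* Write $u=u(x)$. The sequence $x'_t=x_t+e_t$ is an $f_{a'}$-orbit with $e_m=0$ if and only if
$$
e_t=-\sum_{j=1}^{m-t}\frac{r_{t+j-1}}{(f_a^j)'(x_t)},\qquad r_t=(a'-a)x_t'(1-x_t')-ae_t^2 .
$$
By Lemma A.1(c), $\sum_j|(f_a^j)'(x_t)|^{-1}\le B_1/u$ with $B_1=m^C$. If $u\ge6B_1\sqrt\delta$, then $|r_t|\le3\delta$ on the cube $\max_t|e_t|\le3B_1\delta/u$. The right-hand side thus maps this cube into itself, and Brouwer's theorem gives a solution. The solution lies in $[0,1]$, because $x_m'$ does and points outside $[0,1]$ never return.

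Take $B_0=100mB_1$. Then $x_t$ and $x_t'$ lie on the same side of $c$ for every $t<m$. An orbit is determined by these sides and its final point. So the map is injective, and is locally given by $(f_{a'}^m)^{-1}\circ f_a^m$. Its Jacobian is
$$
J=\prod_{t<m}\frac{a(x_t-c)}{a'(x_t'-c)},
$$
which satisfies the stated bound. The last assertion follows by exchanging $a$ and $a'$. ∎

**Lemma A.5.** *Under the assumptions of Proposition 3.4, for $t<m_n$ and $u\in[n^{-3/2},1]$,*
$$
\big\|P(|x_t-c|\le u\mid Y_0,\dots,Y_{m_n-1})\big\|_{L^2}\preceq u^{1-\kappa_1}.
$$

*Proof.* The squared norm is at most $P(|x_t-c|\le u)\preceq u$, which settles the case $\kappa_1=1/2$. Let $\kappa_1=1/(\lambda\sigma^2)<1/2$. We may condition on $2m_n$ observations, as this only increases the norm.

The set $\{|x_t-c|\le n^{-3}\}$ contributes $\preceq n^{-3/2}\le u$. It therefore suffices to prove the bound $v^{1-\kappa_1}$ for the event $x_t\in F=\{v/2<|x-c|\le v\}$, for each $v\ge n^{-3}$. We may assume $v\le m_n^{-C}$, since otherwise $1\preceq v$.

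Let $L$ be the largest index with $u_L\ge2v$. By Lemma A.1, $L\lesssim\log n$ and $v\approx u_L\approx D_L^{-1/2}$. By (A.1), $|(f^L)'|\succeq1/v$ on $F$, and $f^L(F)\subset\mathcal C$.

Split $y\in\mathcal Y$ as $(y',y'',y''')$ at the times $t$ and $t+L$. Let $q$ be the density of $L$ observations of the orbit started at $c$, and put $G(y''')=\int_{\mathcal C}g(y'''\mid z)\,dz$. By (ii), $g(y''\mid x)\preceq q(y'')$ for $x\in F$. The upper bound in Lemma A.2 and a change of variables give
$$
p(y;x_t\in F)\preceq v\,p(y')\,q(y'')\,G(y''').
$$

Let $U$ be the union of the $(L-k_L)$-cylinders inside $\mathcal C$, so that $|U|\gtrsim1$. Let $p_*$ be the density of $L$ observations when the start is uniform on $U$. Applying the lower bound in Lemma A.2 twice gives
$$
p(y)\succeq p(y')\,p_*(y'')\,G(y''').
$$
Hence
$$
\int_{\mathcal Y}\frac{p(y;x_t\in F)^2}{p(y)}\,dy\preceq v^2\int\frac{q^2}{p_*}\le v^2e^{L/\sigma^2}.
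$$
The last step is Jensen's inequality, as $p_*$ is a mixture of Gaussian densities whose means are within $\sqrt L$ of the mean of $q$. Finally, $e^{L/\sigma^2}\lesssim D_L^{\kappa_1}\preceq v^{-2\kappa_1}$, and the complement of $\mathcal Y$ is negligible. ∎
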